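# Unirulings of Cyclic Covers of $\mathbb{CP}^m\times\mathbb{CP}^n$

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

This paper determines which of the cyclic covers studied in [Kollár96] are ruled. Let $X_{2a,2}\to\mathbb{CP}^m\times\mathbb{CP}^1$ be the double cover branched along a very general hypersurface of bidegree $(2a,2)$. Let $X_{3a,3}\to\mathbb{CP}^m\times\mathbb{CP}^2$ be the cyclic triple cover branched along a very general hypersurface of bidegree $(3a,3)$. Over $\mathbb{CP}^m$, the first is a conic bundle and the second is a family of cubic surfaces.

A *uniruling* of $X$ is a dominant rational map $Y\times\mathbb P^1\dashrightarrow X$ with $\dim Y=\dim X-1$. Reduction to positive characteristic gives the following.

**1.1 Theorem** [Kollár96, 1.2–3].

*(1.1.1) If $m\ge2$ and $2a>m+1$, then every uniruling of $X_{2a,2}$ has even degree.*

*(1.1.2) If $m\ge1$ and $3a>m+1$, then $X_{3a,3}$ is not ruled.* □

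Later work has concentrated on stable rationality, using specialization of the diagonal [Voisin15; CTP16]. For conic bundles and del Pezzo fibrations over $\mathbb P^m$, stable irrationality is proved in [Ahmadinezhad-Okada18; Krylov-Okada17] when the degree grows linearly with $m$. The logarithmic bound of [Schreieder19] was extended to products of projective spaces in [Lange-Zhang25]; see also [Nicaise-Ottem22; Lüders-Fiammengo26]. For hypersurfaces in a single projective space, the dependence on the dimension was removed in [Hotchkiss26; BBPZ26].

Such results do not exclude ruledness, since $Y\times\mathbb P^1$ is stably irrational whenever $Y$ is. The recent nonruledness bound of [Fiammengo26] for hypersurfaces, which sharpens [Kollár95], is still linear in the dimension.

We show that no inequality between $a$ and $m$ is needed in (1.1).

**1.2 Theorem.** *Let $m\ge2$. Every uniruling of $X_{2a,2}$ has even degree if and only if $a\ge2$.*

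*If $a\ge2$ and $m\ge3$, then moreover $X_{2a,2}$ is neither retract rational nor stably birational to a variety of smaller dimension.*

**1.2.1 Remarks.** (1.2.1.1) For $a=1$ the second projection is a quadric bundle over $\mathbb P^1$, so $X_{2,2}$ is rational by Tsen's theorem. Every conic bundle has a uniruling of degree 2, obtained by base change to a bisection. Thus both the range and the divisibility in (1.2) are optimal.

(1.2.1.2) The case $m=2$ is contained in (1.1.1). The proof for $m\ge3$ is independent of (1.1). It also gives a Zariski dense set of examples defined over $\mathbb Q$; see (5.1.1).

**1.3 Theorem.** *Let $m\ge1$ and $a\ge1$. Every uniruling of $X_{3a,3}$ has even degree, so $X_{3a,3}$ is not ruled. It is neither retract rational nor stably birational to a variety of smaller dimension.*

*If $m\ge2$ and $a\ge2$, then the degree of every uniruling is divisible by $6$.*

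**1.3.1 Remark.** The number 6 is optimal. Let $Y$ be a general plane section of a smooth cubic surface over a field of characteristic 0. The tangent plane sections at the points of $Y$ form a uniruling. Its degree is the intersection number of $Y$ with a polar quadric, which is 6.

The condition $a\ge2$ cannot be dropped. For $m\ge14$, the generic fiber of $X_{3,3}\to\mathbb P^2$ is a cubic containing a line, by the Tsen–Lang theorem. Hence $X_{3,3}$ is birational to a conic bundle.

The next statement replaces the bounds $c\ge m+3$ and $c\ge m+4$ of [Kollár96, 1.4].

**1.4 Theorem.** *Let $X$ be a very general hypersurface of one of the following types.*

*(1.4.1) Bidegree $(c,2)$ in $\mathbb{CP}^m\times\mathbb{CP}^2$, where $c\ge3$ and $m\ge4$, or $c\ge4$ and $m=3$.*

*(1.4.2) Bidegree $(c,3)$ in $\mathbb{CP}^m\times\mathbb{CP}^3$, where $c\ge3$ and $m\ge2$.*

*Then every uniruling of $X$ has even degree, and $X$ is neither retract rational nor stably birational to a variety of smaller dimension.*

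For $c\le2$ these hypersurfaces are rational once $m\ge4$, respectively $m\ge8$, again by Tsen–Lang. In those dimensions (1.4) is therefore a complete answer.

**1.5 Generalizations.** The proof also applies to covers of higher degree. Let $d\ge3$, $m,n\ge2$ and $a,b\ge1$. Consider the degree $d$ cyclic cover of $\mathbb{CP}^m\times\mathbb{CP}^n$ branched along a very general hypersurface of bidegree $(ad,bd)$. We show in (5.2) that the degree of each of its unirulings is divisible by every prime $p<d$.

The method does not decide whether *every* smooth member of these families is nonruled.

**1.6 Outline of the proof.** The plan comes from [Kollár96]: degenerate to a fibration whose rational curves must lie in the fibers, and then study the generic fiber over a nonclosed field. Here the degeneration takes place in characteristic 0 and the base is an elliptic curve.

Section 2 introduces a weak form of ruledness which is preserved by specialization. In Section 3 we let the equation become singular along an elliptic curve $C$ and pass to the normal cone of $C$. A degeneration of this kind, along a Segre variety, is used in [BBPZ26]. The limit is a hypersurface over $\mathbb C(C)$, and it is enough to show that its diagonal is nonzero modulo $p$ on every nonempty open set.

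Section 4 proves this for hypersurfaces of the form
$$
f(v,w)+tu_1^p+u_1u_2^p+\dots+u_{r-1}u_r^p=0,
$$
where $(f=0)$ has positive genus and $t$ is a local parameter on $C$. The degree of this equation does not grow with $r$, which is why the dimension disappears from the bounds. The proof is by induction on $r$, passing at each step to the fixed locus of an automorphism of order $p$.

Section 5 gives the equations of the degenerations.

**1.7 Terminology.** Varieties are integral, and $p$ is a prime. "Very general" may be taken to mean that the coefficients of the equation are algebraically independent over $\mathbb Q$. The genus of a curve is its geometric genus.

We write $\operatorname{Ch}_i=\operatorname{CH}_i/p$. We use the localization sequence, homotopy invariance, intersection with a Cartier divisor and specialization as in [Fulton98, 1.8, 1.9, 2.3, 2.6, 20.3]. None of these requires smoothness or properness.

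## 2. Rational curves through the generic point

**2.1 Definition.** Let $X$ be a proper scheme over a field $F$, and let $L\supset F$ be a field. A *chain* from $P\in X(L)$ to $Q\in X(L)$ is a sequence of $F$-morphisms $h_1,\dots,h_l:\mathbb P^1_L\to X$ with
$$
h_1(0)=P,\qquad h_i(\infty)=h_{i+1}(0),\qquad h_l(\infty)=Q.
$$
The existence of a chain is Manin's R-equivalence.

Assume that $X$ is a variety. An $L$-point is *generic* if its image is the generic point of $X$. We call $X$ *$p$-shrinkable* if, for some finite extension $L/F(X)$ of degree prime to $p$, there is a chain from the tautological point $\eta\in X(L)$ to a point which is not generic.

(2.1.1) We may stop the chain at the first endpoint which is not generic. Then every $h_i(0)$ is generic. So the $h_i$ lift to any proper variety birational to $X$, and the lifts form a chain with the same properties. Being $p$-shrinkable is therefore a birational property, and we use the term for nonproper varieties as well.

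**2.2 Lemma.** *Let $X$ be a complex variety of positive dimension which is not $p$-shrinkable. Then $p$ divides the degree of every uniruling of $X$. Moreover, $X$ is neither retract rational nor stably birational to a variety of smaller dimension.*

*Proof.* We may assume that $X$ is proper. If one of the conclusions fails, then there exist

- a variety $Y$ with $\dim Y<\dim X$,
- an open set $W\subset Y\times\mathbb P^N$ and a morphism $\phi:W\to X$,
- an extension $L/\mathbb C(X)$ of finite degree prime to $p$, and a point $(y,z)\in W(L)$ with $\phi(y,z)=\eta$.

For a uniruling, take $L=\mathbb C(Y\times\mathbb P^1)$. In the other two cases take $L=\mathbb C(X)$, with $Y$ a point if $X$ is retract rational.

Since $\mathbb P^N(\mathbb C)$ is dense in $\mathbb P^N_L$, there is a $z_0\in\mathbb P^N(\mathbb C)$ with $(y,z_0)\in W(L)$. The line through $z$ and $z_0$ gives a morphism $\mathbb P^1_L\to X$ joining $\eta$ to $\phi(y,z_0)$. The latter point is defined over a residue field of $Y$. This field has transcendence degree less than $\dim X$, so the point is not generic. □

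The next result is an analog of Matsusaka's theorem on the specialization of ruledness [Matsusaka68]. It rests on the specialization of R-equivalence, cf. [Kollár04], whose proof we recall.

**2.3 Proposition.** *Let $R$ be a complete discrete valuation ring with algebraically closed residue field $k$ and fraction field $F$ of characteristic $0$. Let $\mathcal X$ be flat and quasi-projective over $R$. Assume that $\mathcal X_{\bar F}$ and $E=\mathcal X_k$ are varieties. If $\mathcal X_{\bar F}$ is $p$-shrinkable, then so is $E$.*

*Proof.* A finite extension of $R$ does not change $E$. We may thus assume that the field $L$ and the chain of (2.1) are defined over $F$. Let $\bar{\mathcal X}$ be a projective closure of $\mathcal X$, and write $X=\bar{\mathcal X}_F$.

The local ring of $\mathcal X$ at the generic point of $E$ is a discrete valuation ring of $F(X)$. The ramification indices and residue degrees of its extensions to $L$ satisfy $\sum e_if_i=[L:F(X)]$. Hence one extension $\mathcal O\subset L$ has a residue field $\kappa$ of degree prime to $p$ over $k(E)$. Consider the reduction map
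$$
X(L)=\bar{\mathcal X}(\mathcal O)\longrightarrow\bar{\mathcal X}_k(\kappa).
$$

We claim that points joined by a chain reduce to points joined by a chain. A morphism $\mathbb P^1_L\to X$ extends to a morphism $\Sigma\to\bar{\mathcal X}$, where $\Sigma$ is obtained from $\mathbb P^1_{\mathcal O}$ by repeatedly blowing up closed points of the special fiber. It suffices to see that any two $\kappa$-points of the special fiber of $\Sigma$ are joined by a chain.

This is clear for $\mathbb P^1_{\mathcal O}$. When a point $Q$ is blown up, the nonconstant members of a chain lift. Any resulting gap is between two $\kappa$-points over $Q$. In that case $Q$ is a $\kappa$-point, and the exceptional curve $\mathbb P^1_\kappa$ fills the gap. This proves the claim.

The tautological point of $X$ reduces to the tautological point of $E$. The only point of $X$ which specializes to the generic point of $E$ is the generic point of $X$. So we obtain a chain in $\bar{\mathcal X}_k$ from the tautological point of $E$ to a point which is not a generic point of $E$.

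Stop this chain at the first endpoint which is not a generic point of $E$. Each remaining curve meets the open set $E$, hence lies in its closure. Thus $E$ is $p$-shrinkable. □

## 3. A nonruledness criterion

**3.1 Definition.** A variety $Y$ over a field $K$ has *essential diagonal modulo $p$* if
$$
[\Delta_U]\ne0\quad\text{in}\quad\operatorname{Ch}_{\dim Y}(U\times_KU)
$$
for every nonempty open set $U\subset Y$.

This is a mod $p$ form of having maximal essential $\operatorname{CH}_0$-dimension in the sense of [Voisin17]. Diagonals of open varieties are also used in [Lange-Zhang25].

**3.2 Lemma.** *Let $E\to C$ be a dominant morphism of varieties over an algebraically closed field $k$, where $C$ is a curve of positive genus. Put $K=k(C)$. If the generic fiber $E_K$ has essential diagonal modulo $p$, then $E$ is not $p$-shrinkable.*

*Proof.* Both properties are birational, so we may assume that $E$ is proper and $C$ is smooth and proper. Suppose that there is a chain over $L$, as in (2.1), from $\eta$ to a nongeneric point $\eta'$.

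Every $L$-morphism $\mathbb P^1_L\to C_L$ is constant. So the chain consists of $K$-morphisms $\mathbb P^1_L\to E_K$. Consequently $[\eta]=[\eta']$ in $\operatorname{CH}_0(E_K\times_KL)$.

Let $U\subset E_K$ be the complement of the closure of the image of $\eta'$. Then $[\eta]=0$ in $\operatorname{CH}_0(U_L)$. Pushing forward shows that $[L:K(U)]\cdot[\eta]=0$ in $\operatorname{CH}_0(U_{K(U)})$, hence $[\eta]=0$ in $\operatorname{Ch}_0(U_{K(U)})$.

The last group is the direct limit of the groups $\operatorname{Ch}_{\dim U}(U'\times_KU)$ over nonempty open sets $U'\subset U$, and $[\eta]$ is the class of the diagonal. Thus $[\Delta_{U'}]=0$ for some $U'$, a contradiction. □

**3.3 Theorem.** *Let $\mathcal L$ be the complex span of finitely many monomials in $N+1$ variables, and assume that its general member is irreducible. Let $g_1,\dots,g_N$ be regular functions on an affine open set $A\subset\mathbb A^{N+1}$, whose zero scheme is an integral curve $C$ of positive genus. Let*
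$$
\Phi\in\mathcal O(A)[\epsilon][U_1,\dots,U_N],
$$
*and let $\Phi_0$ be obtained by setting $\epsilon=0$ and restricting the coefficients to $C$. Assume the following.*

*(3.3.1) $H_\epsilon:=\Phi(g_1/\epsilon,\dots,g_N/\epsilon)$ lies in $\mathcal L\otimes\mathbb C[\epsilon,\epsilon^{-1}]$.*

*(3.3.2) $E:=(\Phi_0=0)\subset C\times\mathbb A^N$ is an integral hypersurface dominating $C$, and its generic fiber has essential diagonal modulo $p$.*

*Then the hypersurface defined by a very general member of $\mathcal L$ is not $p$-shrinkable.*

*Proof.* Let $R=\mathbb C[[\epsilon]]$, with fraction field $F$. Choose $G\in\mathcal L$ whose coefficients are algebraically independent over the field generated by the complex numbers occurring in $H_\epsilon$. Define $\mathcal X\subset(A\times\mathbb A^N)_R$ by
$$
g_i=\epsilon U_i\quad(1\le i\le N),\qquad\Phi+\epsilon G=0.
$$
The special fiber is $E$. Its codimension in $A\times\mathbb A^N$ is $N+1$, the number of equations, so $\mathcal X$ is flat over $R$. The generic fiber is an open subset of the hypersurface $(H_\epsilon+\epsilon G=0)$.

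The coefficients of $H_\epsilon+\epsilon G$ are algebraically independent over $\mathbb Q$. Let $H\in\mathcal L$ be any member with algebraically independent coefficients. There is an isomorphism of abstract fields $\bar F\cong\mathbb C$ carrying $H_\epsilon+\epsilon G$ to $H$. In particular $\mathcal X_{\bar F}$ is a variety.

If $(H=0)$ were $p$-shrinkable, then $E$ would be $p$-shrinkable by (2.3). This contradicts (3.2). □

## 4. Hypersurfaces over nonclosed fields

In this section $k$ is an algebraically closed field of characteristic different from $p$. Fix an irreducible polynomial $f\in k[v,w]$ defining a curve of positive genus. Put $u_0=t$ and
$$
f_r=f(v,w)+\sum_{i=1}^ru_{i-1}u_i^p\qquad(r\ge0).
$$
By induction and Eisenstein's criterion, $f_r=f_{r-1}+u_{r-1}u_r^p$ is irreducible, both over $k[t,t^{-1}]$ and over $k(t)$.

Let $K$ be the function field of a smooth projective curve over $k$. Let $o$ be a point of this curve and $t\in K$ a local parameter at $o$. For $c\in K^*$, define the *order* of the term $c\,v^iw^ju_1^{n_1}\cdots u_r^{n_r}$ to be
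$$
\operatorname{ord}_o(c)+\sum_l n_l(-1/p)^l.
$$
All terms of $f_r$ have order 0.

**4.1 Theorem.** *Let $\Phi_0\in K[v,w,u_1,\dots,u_r]$ be irreducible. Assume that every term of $\Phi_0-f_r$ has positive order. Then $(\Phi_0=0)\subset\mathbb A^{r+2}_K$ has essential diagonal modulo $p$.*

For $p=2$, $r=1$ and $f=w^2+v^3+1$, the equation $f_r=0$ defines a Châtelet surface. To treat all $r$, we regard $t$ as a variable and use a torus action. We need the following description of Chow groups.

**4.2 Proposition** [FMSS95, Theorem 1]. *Let $\mathbb G_m$ act on a scheme $P$ of finite type over $k$. Then $\operatorname{CH}_i(P)$ is the free abelian group on the stable $i$-dimensional subvarieties, modulo the divisors of rational eigenfunctions on stable $(i+1)$-dimensional subvarieties.* □

The next lemma compares a cyclic cover with its fixed locus, in the spirit of Smith theory.

**4.3 Lemma.** *Let $Q$ be a variety with a $\mathbb G_m$-action for which $\mu_p$ acts trivially. Let $\theta\ne0$ be a regular function of weight $p$. Let $\pi:P\to Q$ be the cyclic cover $u^p=\theta$, and lift the action by giving $u$ weight $1$. Identify $Z=(u=0)\subset P$ with $(\theta=0)\subset Q$, and denote the inclusions by $i:Z\to P$ and $j:Z\to Q$. Then the subgroup $j^*\operatorname{Ch}_{l+1}(Q)\subset\operatorname{Ch}_l(Z)$ contains*

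*(4.3.1) the image of $i^*:\operatorname{Ch}_{l+1}(P)\to\operatorname{Ch}_l(Z)$, and*

*(4.3.2) the kernel of $i_*:\operatorname{Ch}_l(Z)\to\operatorname{Ch}_l(P)$.*

*Proof.* Let $W\subset P$ be a stable subvariety not contained in $Z$, and put $W'=\pi(W)$. The group $\mu_p$ acts faithfully on $k(W)=k(W')(u)$ and trivially on $k(W')$. So this is a Galois extension of degree $p$.

An eigenfunction $\phi$ of weight $e$ on $W$ has the form $u^e\psi$ with $\psi\in k(W')$. Its norm is $\pm\theta^e\psi^p$. Therefore, as cycles,
$$
\pi_*\operatorname{div}_W(\phi)=e\operatorname{div}_{W'}(\theta)+p\operatorname{div}_{W'}(\psi).\tag{4.3.3}
$$

Taking $\phi=u$ gives $i^*[W]=j^*[W']$. If instead $W\subset Z$, then $i^*[W]=0$ because $Z$ is a principal divisor. By (4.2), this proves (4.3.1).

Now represent an element of $\ker i_*$ by a stable cycle $z$ on $Z$. By (4.2) there is an equality of cycles on $P$
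$$
z=pz'+\sum_\nu\operatorname{div}_{W_\nu}(\phi_\nu),
$$
where the $W_\nu$ are stable and $\phi_\nu$ is an eigenfunction of some weight $e_\nu$. Apply $\pi_*$ and use (4.3.3) to get
$$
z\equiv\sum_{W_\nu\subset Z}\operatorname{div}_{W_\nu}(\phi_\nu)+\sum_{W_\nu\not\subset Z}e_\nu\operatorname{div}_{W'_\nu}(\theta)\pmod p.
$$
Every term is supported on $Z$, so this is a congruence of cycles on $Z$. The first sum is rationally trivial on $Z$. The second represents $j^*\sum e_\nu[W'_\nu]$. □

**4.4 Proposition.** *Let $T=\operatorname{Spec}k[t,t^{-1}]$ and $Y_r=(f_r=0)\subset T\times\mathbb A^{r+2}$. For every nonempty open set $U\subset Y_r$, the class $[\Delta_U]$ is nonzero in $\operatorname{Ch}_{r+2}(U\times_TU)$.*

*Proof.* The variety $Y_r$ has dimension $r+2$. Let $\mathbb G_m$ act on it with weights
$$
\operatorname{wt}v=\operatorname{wt}w=0,\qquad\operatorname{wt}u_i=(-p)^{r-i}\quad(0\le i\le r).
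$$
It acts diagonally on fiber products over $T$. Suppose that $[\Delta_U]=0$.

*Step 1. We may assume that $U$ is stable.* Shrink $U$ so that $U=(h\ne0)$ for a regular function $h$. Write $h=\sum_{j\ge0}h_j$, where $h_j$ has weight $e+j$ and $h_0\ne0$. Set
$$
\mathcal U=\Big(\sum\lambda^jh_j\ne0\Big)\subset Y_r\times\mathbb A^1_\lambda .
$$
The action of $\lambda$ identifies the generic fiber of $\mathcal U\times_{T\times\mathbb A^1}\mathcal U\to\mathbb A^1$ with $(U\times_TU)_{k(\lambda)}$, compatibly with the diagonals. Specializing to $\lambda=0$ shows that the diagonal class also vanishes for the stable open set $(h_0\ne0)$.

*Step 2. The case $r=0$.* After shrinking, $U=T\times\Gamma$, where $\Gamma$ is a smooth open subset of the curve $(f=0)$. Restriction to $t=1$ shows that $\Delta_\Gamma$ is divisible by $p$ in $\operatorname{Pic}(\Gamma\times\Gamma)$.

Let $J\ne0$ be the Jacobian of the smooth completion $\bar\Gamma$. Divisors on $\bar\Gamma\times\bar\Gamma$ act on $J$, and fibers of the two projections act as zero. This gives a homomorphism $\operatorname{Pic}(\Gamma\times\Gamma)\to\operatorname{End}(J)$ sending $\Delta_\Gamma$ to the identity. The identity is not divisible by $p$, a contradiction.

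*Step 3. From $r$ to $r-1$.* Let $r\ge1$. The divisor $(u_r=0)\subset Y_r$ is $Y_{r-1}$. Remove from $Y_r$ the locus $(u_{r-1}=0)$ and all irreducible components of $Y_r\setminus U$ other than $Y_{r-1}$. We obtain a stable open set $V$ such that
$$
S:=V\cap Y_{r-1}\ne\emptyset\qquad\text{and}\qquad V\setminus S\subset U.
$$
The subgroup $\mu_p$ acts only on the coordinate $u_r$. Forgetting this coordinate exhibits $V$ as the cyclic cover
$$
u_r^p=-f_{r-1}/u_{r-1}
$$
of a stable open set $B\subset T\times\mathbb A^{r+1}$. The branch divisor is $S$.

The diagonal class vanishes on $(V\setminus S)\times_T(V\setminus S)$. By the localization sequence,
$$
[\Delta_V]=\alpha_1+\alpha_2\quad\text{in}\quad\operatorname{Ch}_{r+2}(V\times_TV)
$$
for some $\alpha_1\in\operatorname{Ch}_{r+2}(S\times_TV)$ and $\alpha_2\in\operatorname{Ch}_{r+2}(V\times_TS)$, where we omit the pushforwards from the notation.

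Intersect this equality with the principal divisor $S\times_TV$. The left side gives $[\Delta_S]$, and $\alpha_1$ gives zero. Let $\alpha\in\operatorname{Ch}_{r+1}(S\times_TS)$ be the intersection of $\alpha_2$ with the divisor $S\times_TS\subset V\times_TS$. We conclude that
$$
[\Delta_S]-\alpha\in\ker\big(\operatorname{Ch}_{r+1}(S\times_TS)\to\operatorname{Ch}_{r+1}(S\times_TV)\big).
$$

Apply (4.3.2) to the cover $S\times_TV\to S\times_TB$. It shows that $[\Delta_S]-\alpha$ is the restriction of a class in $\operatorname{Ch}_{r+2}(S\times_TB)$. Apply (4.3.1) to the cover $V\times_TS\to B\times_TS$. It shows that $\alpha$ is the restriction of a class in $\operatorname{Ch}_{r+2}(B\times_TS)$.

Now $S\times_TB$ is open in $S\times\mathbb A^{r+1}$. Hence every class in $\operatorname{Ch}_{r+2}(S\times_TB)$ is pulled back from a 1-cycle on $S$. The same holds for $B\times_TS$. Let $U'\subset S$ be the complement of the supports of the two 1-cycles that occur. It is nonempty because $\dim S=r+1\ge2$.

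Both $[\Delta_S]-\alpha$ and $\alpha$ vanish on $U'\times_TU'$. Thus $[\Delta_{U'}]=0$, which contradicts the statement for $r-1$. □

*Proof of (4.1).* Define a discrete valuation on $K(\lambda)$ by
$$
\sum c_j\lambda^j\longmapsto\min_j\big(p^r\operatorname{ord}_o(c_j)+j\big).
$$
Let $\mathcal O$ be its valuation ring. The residue field is $k(t')$, where $t'$ is the class of $t/\lambda^{p^r}$.

Substitute $u_i=\lambda^{e_i}u'_i$, where $e_i=p^r(-1/p)^i\in\mathbb Z$. A term of order $\delta$ then has a coefficient of valuation $p^r\delta$. So $\Phi_0$ becomes a polynomial over $\mathcal O$ whose reduction is $f_r$, written in the variables $t',v,w,u'_i$. It defines a flat $\mathcal O$-scheme $\mathcal Y$ whose special fiber is the generic fiber of $Y_r\to T$.

Suppose that $[\Delta_U]=0$, where $U$ is the complement of a proper closed subset $D\subset(\Phi_0=0)$. Let $\mathcal U\subset\mathcal Y$ be the complement of the closure of $D_{K(\lambda)}$. Its special fiber $U_0$ is nonempty for dimension reasons. Specialization on $\mathcal U\times_{\mathcal O}\mathcal U$ gives $[\Delta_{U_0}]=0$. This relation spreads out over an open subset of $T$, contradicting (4.4). □

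## 5. Degenerations along elliptic curves

By (2.2), it remains to prove that the varieties of the introduction are not $p$-shrinkable for the relevant primes. We apply (3.3) to their affine equations.

We write $x_i$ for affine coordinates on $\mathbb P^m$, and $s$ or $s_j$ for those on the second factor. For a degree $d$ cyclic cover, $\mathcal L$ is spanned by $y^d$ and the monomials in $(x,s)$ of at most the given bidegree. For a hypersurface, $\mathcal L$ is spanned by all monomials of at most the given bidegree. The variables $U_1,\dots,U_N$ of (3.3) are called $w,v,u_1,\dots,u_r$, in this order.

In every example, $\Phi_0$ is monic in $w$ and becomes $f$ when all $u_i$ with $i\ge1$ are set to zero. As $f$ is absolutely irreducible, $\Phi_0$ is irreducible over $\mathbb C(C)$, and $E$ is integral and dominates $C$. By (4.1), only two things need to be checked: the terms of $\Phi_0-f_r$ have positive order, and the degree condition (3.3.1) holds.

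**5.1 Proof of (1.2).** By (1.2.1) we may assume that $a\ge2$ and $m\ge3$. Put $q=x_1^2+x_2^2+x_3^2-1$ and
$$
(g_1,\dots,g_N)=(y,\ x_3-sx_2,\ q,\ x_1-s,\ x_4,\dots,x_m).
$$
Thus $r=m-1$. The curve $C$ is isomorphic to the smooth affine curve
$$
(1+s^2)(1+x_2^2)=2.
$$
It is birational to $z^2=1-s^4$, so it has genus 1. The function $t=s$ is a local parameter at the point $o$ where $(s,x_2)=(0,1)$.

Take $p=2$, $f=w^2+v^3+1$ and
$$
\Phi=w^2+(v-x_2u_2)v^2+1+su_1^2+u_1u_2^2+\dots+u_{r-1}u_r^2 .
$$
The only term of $\Phi_0-f_r$ is $-x_2u_2v^2$, which has order $1/4$. Since
$$
(x_3-sx_2)-x_2(x_1-s)=x_3-x_1x_2,
$$
we obtain
$$
\begin{aligned}
H_\epsilon={}&1+\epsilon^{-2}\big(y^2+sq^2\big)\\
&+\epsilon^{-3}\Big((x_3-x_1x_2)(x_3-sx_2)^2+q\,(x_1-s)^2+(x_1-s)x_4^2+\sum_{i=5}^mx_{i-1}x_i^2\Big).
\end{aligned}
$$
For $m=3$ the terms involving $x_4,x_5,\dots$ are absent. Apart from $y^2$, every term has degree at most 4 in $x$ and at most 2 in $s$. Hence $X_{2a,2}$ is not 2-shrinkable. □

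**5.1.1 Remark.** These data have integer coefficients, and both $C$ and $(f=0)$ remain smooth of genus 1 modulo 5. In the construction of $\mathcal X$ in (3.3), we can therefore take $R$ to be the Witt ring of $\bar{\mathbb F}_5$ and $\epsilon=5$. The results (2.3), (3.2) and (4.1) apply as stated.

Let $G\in\mathbb Z[x,s]$ have bidegree at most $(2a,2)$, and assume that $H_5+5G$ is absolutely irreducible. Then the complex double cover $(H_5+5G=0)$ is not 2-shrinkable. These covers are defined over $\mathbb Q$ and are Zariski dense in the family.

**5.2 Proof of (1.5), and of the first part of (1.3) for $m\ge2$.** Consider the following polynomials of bidegree $(1,1)$:
$$
\beta_1=x_1-s_1,\qquad\beta_2=s_2-s_1x_2,\qquad\beta_3=x_2s_2+x_1s_1+x_2 .
$$
Eliminating $s_1,s_2$ identifies their zero scheme $C\subset\mathbb A^4$ with the plane cubic
$$
\gamma:=x_1x_2^2+x_1^2+x_2=0.
$$
Its projective closure is smooth, so $C$ has genus 1. The function $t=x_1$ is a local parameter at the origin $o$.

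Let $p<d$, and take
$$
(g_1,\dots,g_N)=(y,\ \beta_1,\ \beta_3,\ \beta_2,\ x_3,\dots,x_m,\ s_3,\dots,s_n).
$$
Put $f=w^d+v^2+1$, which has positive genus since $d\ge3$, and put $\Phi=f_r$.

Apart from $y^d$, each term of $H_\epsilon$ is, up to a power of $\epsilon$, a product of at most $p+1\le d$ polynomials of bidegree at most $(1,1)$. So (3.3.1) holds, and the cover is not $p$-shrinkable. The case $d=3$, $n=2$, $b=1$, $p=2$ is the one needed for (1.3). □

**5.3 Proof of the second part of (1.3).** Keep $C$, $t$, $f$ and the $g_i$ of (5.2), with $d=3$ and $n=2$. Now take $p=3$ and
$$
\Phi=f_r+\big((x_1+x_2^2)v-x_2u_2\big)u_2^3 .
$$
The added terms have positive order, because $u_2$ has order $1/9$ and the coefficients are regular at $o$. We have the identity
$$
\beta_3-x_2\beta_2+(x_1+x_2^2)\beta_1=\gamma .
$$
Hence $H_\epsilon$ is a combination of
$$
y^3,\quad\beta_1^2,\quad1,\quad x_1\beta_3^3,\quad\gamma\beta_2^3,\quad\beta_2x_3^3,\quad x_{i-1}x_i^3\ \ (4\le i\le m).
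$$
For $m=2$ the list ends with $\gamma\beta_2^3$. Apart from $y^3$, these have bidegree at most $(6,3)$. So $X_{3a,3}$ is not 3-shrinkable for $a\ge2$ and $m\ge2$. Together with (5.2), this gives divisibility by 6. □

**5.4 Proof of (1.3) for $m=1$.** Let $\bar C$ be a smooth cubic in the dual projective plane, so that each $z\in\bar C$ defines a line $\ell_z\subset\mathbb P^2$. Choose a degree 3 map $\xi:\bar C\to\mathbb P^1$ such that $\xi^*\mathcal O(1)\not\cong\mathcal O_{\bar C}(1)$ and some fiber has the form $o+2o'$ with $o\ne o'$.

The lines $\{\xi(z)\}\times\ell_z$ sweep out a surface of bidegree $(3,3)$ in $\mathbb P^1\times\mathbb P^2$. Let $\Theta$ be its affine equation. The general fiber over $\mathbb P^1$ is a triangle. The vertices trace out a curve $C$, and sending $z$ to the vertex opposite $\ell_z$ is a birational map from $\bar C$ to $C$.

At a general point of $C$ the surface has two smooth transversal branches. They correspond to the two other points in the fiber of $\xi$ through $z$. So the double cover of $\bar C$ which separates the branches is ramified at $o$.

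The leading term of $\Theta$ along $C$ is therefore a nondegenerate binary quadratic form over $\mathbb C(C)$, whose discriminant has odd order at $o$. By Tsen's theorem it represents 1. It is thus equivalent to $v^2+tu_1^2$, where $t$ is a local parameter at $o$.

On a suitable affine open set meeting $C$, we can consequently find generators $g_2,g_3$ of the ideal of $C$, and a lift of $t$, such that
$$
\Theta=g_2^2+tg_3^2+\Psi(g_2,g_3).
$$
Here $\Psi$ is a cubic form with regular coefficients. Add the variable $g_1=y$, and take $p=2$, $r=1$, $f=w^3+v^2+1$ and
$$
\Phi=w^3+v^2+1+tu_1^2+\epsilon\Psi(v,u_1).
$$
Then $\Phi_0=f_1$ and $H_\epsilon=\epsilon^{-3}y^3+\epsilon^{-2}\Theta+1$. Hence $X_{3a,3}$ is not 2-shrinkable for any $a\ge1$. □

**5.5 Proof of (1.4).** Condition (3.3.1) is preserved when $\mathcal L$ is enlarged.

Regard $(s,y)$ in (5.1) as affine coordinates on $\mathbb P^2$. Then $H_\epsilon$ has bidegree at most $(4,2)$, which gives (1.4.1) for $c\ge4$. Likewise, regard $(s_1,s_2,y)$ in (5.2), with $d=3$ and $n=p=2$, as affine coordinates on $\mathbb P^3$. This gives (1.4.2).

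There remains the case of bidegree $(3,2)$ with $m\ge4$. Use the curve $C$ and the parameter $t=x_1$ of (5.2), with
$$
(g_1,\dots,g_N)=(\beta_1,\ x_3,\ \beta_2,\ x_4,\ \beta_3,\ x_5,\dots,x_m).
$$
Take $p=2$, $f=w^2+v^3+1$ and $\Phi=f_r$. Then $H_\epsilon$ is a combination of
$$
\beta_1^2,\quad x_3^3,\quad1,\quad x_1\beta_2^2,\quad\beta_2x_4^2,\quad x_4\beta_3^2,\quad\beta_3x_5^2,\quad x_{i-1}x_i^2\ \ (6\le i\le m).
$$
For $m=4$ the list ends with $x_4\beta_3^2$. All of these have bidegree at most $(3,2)$, so the very general hypersurface is not 2-shrinkable. □
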